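\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Aff}{Aff}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cR}{\mathcal R}
\newcommand{\ep}{\varepsilon}
\newcommand{\Esq}{E_{\rm sq}}
\newcommand{\Ecl}{E_{\rm cl}}
\newcommand{\ts}{\widetilde\sigma}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}

\title{On the infimum defining squashed entanglement and the irreversibility of full rank states}
\author{Claude}
\date{Autonomous unpublished manuscript}

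\begin{document}
\maketitle

\begin{abstract}
The squashed entanglement of a bipartite state is an infimum over extensions of arbitrary finite dimension. It has been asked since its introduction whether this dimension can be bounded. We show that it cannot, already for two qubits: for every entangled state of full rank, no finite dimensional extension attains the infimum. More strongly, extensions whose marginal is dominated by a fixed multiple of the maximally mixed state stay bounded away from the optimum, whatever their dimension. The proof passes to a tracial ultraproduct of matrix algebras and analyses the optimality conditions there. As an application we show that every entangled state of full rank is irreversible: its entanglement cost strictly exceeds its squashed entanglement, and hence its distillable entanglement.
\end{abstract}

\section{Introduction}

\subsection*{General background}

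Let $\rho$ be a state on a tensor product $A\otimes B$ of finite dimensional Hilbert spaces. Its \emph{entanglement cost} $E_C(\rho)$ is the amount of pure entanglement per copy that is needed to prepare many copies of $\rho$ by local operations and classical communication. Its \emph{distillable entanglement} $E_D(\rho)$ is the amount that can be recovered from them. Both quantities involve a limit over the number of copies and are rarely known.

Christandl and Winter \cite{CW} found a quantity between the two whose definition involves one copy only. An \emph{extension} of $\rho$ is a state $\sigma$ on $A\otimes B\otimes E$ with marginal $\sigma_{AB}=\rho$. With $S$ denoting the von Neumann entropy, its conditional mutual information is
\begin{equation}\label{eq:I}
I(\sigma)=I(A:B|E)_\sigma=S(\sigma_{AE})+S(\sigma_{BE})-S(\sigma)-S(\sigma_E),
\end{equation}
which is nonnegative by strong subadditivity. The \emph{squashed entanglement} is
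\begin{equation}\label{eq:Esq}
\Esq(\rho)=\tfrac12\inf\{I(\sigma):\ \sigma_{AB}=\rho,\ \dim E<\infty\}.
\end{equation}
It satisfies $E_D\le\Esq\le E_C$ \cite{CW}, and it is positive exactly on the entangled states \cite{BCY,LW}. Throughout, logarithms are natural and $|A|=\dim A$.

The dimension of $E$ in \eqref{eq:Esq} is unrestricted. Whether it can be bounded, and whether the infimum is attained at all, was left open in \cite{CW}. This is a standard example of the missing dimension bounds for auxiliary quantum systems \cite{BG}, and it is the reason why numerical minimization in \eqref{eq:Esq} only yields upper bounds. Lower bounds by semidefinite programming are given in \cite{FF}.

A second question is which states are \emph{reversible}, meaning that $E_D=E_C$. Pure states and separable states are. Irreversibility is known for explicit families \cite{VC,VWW,CSW,LR} and for all bound entangled states \cite{YHHS}. It is expected to be typical for mixed entangled states (see \cite{VWW,HHHH}), but we know of no earlier proof of this.

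\subsection*{Our contributions}

We answer both questions on the interior of the state space, that is, for all states of full rank.

Call an extension \emph{$K$-flat} if $\sigma_E\le (K/|E|)\,1_E$, and let $\Esq^K(\rho)$ be obtained by restricting \eqref{eq:Esq} to $K$-flat extensions. These include all extensions with $|E|\le K$, and also extensions of every larger dimension. The parameters $\Esq^K(\rho)$ decrease to $\Esq(\rho)$ as $K\to\infty$. Our first result (Theorem~\ref{thm:gap}) is that, for every entangled state $\rho$ of full rank,
\[
\Esq^K(\rho)>\Esq(\rho)\quad\text{for all }K\ge1 .
\]
In particular the infimum in \eqref{eq:Esq} is not attained, so there is no bound on $|E|$, not even one that depends on $\rho$. Our second result (Theorem~\ref{thm:irr}) is that the same states satisfy
\[
E_D(\rho)\le\Esq(\rho)<E_C(\rho).
\]
Thus almost every entangled state, in any dimension, is irreversible. Explicit examples are the two-qubit states $p\,\phi+(1-p)1/4$, where $\phi$ is a maximally entangled pure state and $1/3<p<1$.

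\medskip
The approach comes from the work of Burgdorf, Laurent and Piovesan \cite{BLP} on the completely positive semidefinite cone, which is also defined through matrices of unbounded size. They treat interior points by duality, and they realize limit points by operators in a tracial ultraproduct of matrix algebras. We use the same two steps. At an interior point, duality replaces the constraint $\sigma_{AB}=\rho$ by a linear term. Flatness then provides a uniform bound on operator norms, so that a minimizing sequence of $K$-flat extensions would give an exact minimizer in the ultraproduct.

The main work is to rule out this minimizer, using the dimension function given by the trace. For matrices the argument runs as follows. Purify the extension by a system $F$, which is then a minimizer too. The optimality conditions allow us to pass to a minimizer for which the support projections of $\sigma_{BE}$ and $\sigma_{BF}$ have scalar partial traces $v$ and $\widetilde v$ over $B$. They also give, writing $d_X$ for the rank of the marginal on $X$,
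\[
v=d_{ABE}/d_{AE}=d_F/d_{BF}=1/\widetilde v .
\]
Since $I(\sigma)\le\log v+\log\widetilde v$, the conditional mutual information vanishes.

\subsection*{Link to other variants of squashed entanglement}

Restricting \eqref{eq:Esq} to classical registers $E$ gives a parameter $\Ecl(\rho)$, which goes back to Tucci \cite{Tu}. Yang, Horodecki and Wang \cite{YHW} introduced the \emph{conditional entanglement of mutual information}
\[
E_I(\rho)=\tfrac12\inf\big\{I(AA':BB')-I(A':B')\big\},
\]
where the infimum is over extensions of $\rho$ by two finite dimensional systems $A',B'$. One has $\Esq\le E_I\le E_C$, and to our knowledge it was open whether the first inequality can be strict. We show that $\Esq(\rho)=E_I(\rho)$ implies $\Esq(\rho)=\Ecl(\rho)$. As $\Ecl$ is attained, our first result then gives
\[
E_D(\rho)\le\Esq(\rho)<E_I(\rho)\le E_C(\rho)
\]
for every entangled state of full rank. This is how the second result is proved.

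Several tools are borrowed. Terms of order $\ep\log(1/\ep)$ in the entropy were used by Siddhu \cite{Si} to detect positive quantum capacity. The symmetry between $E$ and $F$ is well known and is used, e.g., in \cite{FF}. Commuting projections on $AE$ and $BE$ appear in \cite{BV} and in the structure theorem for states with $I(\sigma)=0$ \cite{HJPW}. The repeated application of a recovery channel in Section~\ref{sec:cost} is an idea of Li and Winter \cite{LW}.

\section{Extensions over tracial von Neumann algebras}\label{sec:ext}

In this section we first remove the marginal constraint from \eqref{eq:Esq}. We then recall tracial ultraproducts and some facts about entropy, and describe limits of flat extensions. A reader interested only in a fixed finite dimensional $E$ may take all algebras in Sections~\ref{sec:ext} and~\ref{sec:gap} to be finite dimensional.

\subsection{Linear lower bounds at interior points}

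Let $\eta(t)=-t\log t$. With $S(X)=\Tr\eta(X)$, formula \eqref{eq:I} defines $I(\sigma)$ for positive semidefinite $\sigma$ of any trace. This function is positively homogeneous, and it is additive under direct sums in $E$.

\begin{definition}
A Hermitian matrix $L$ on $A\otimes B$ is a {\rm minorant} if $\Tr(L\sigma_{AB})\le I(\sigma)$ for every finite dimensional $E$ and every $\sigma\ge0$ on $A\otimes B\otimes E$.
\end{definition}

The zero matrix is a minorant. If $L$ is a minorant then so is its transpose $L^{\sf T}$, since $I(\sigma^{\sf T})=I(\sigma)$.

\begin{lemma}\label{lem:minorant}
For every state $\rho$ of full rank there is a minorant $L$ with $\Tr(L\rho)=2\Esq(\rho)$.
\end{lemma}

\begin{proof}
The function $g(X)=\inf\{I(\sigma):\sigma_{AB}=X\}$ on the positive semidefinite cone is finite, positively homogeneous and subadditive. Hence it is convex and has a subgradient $L$ at the interior point $\rho$, that is, $g(X)\ge g(\rho)+\Tr(L(X-\rho))$ for all $X\ge0$. Taking $X=0$ and $X=2\rho$ gives $\Tr(L\rho)=g(\rho)$, and then $g(X)\ge\Tr(LX)$.
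\end{proof}

\subsection{Tracial ultraproducts}

Let $\cU$ be a free ultrafilter on $\mathbb N$ and let $(d_k)$ be a sequence of positive integers. Take the algebra of sequences $(X_k)$ of complex $d_k\times d_k$ matrices that are bounded in operator norm, and divide by the ideal given by $\lim_\cU d_k^{-1}\Tr(X_k^*X_k)=0$. The quotient is the \emph{tracial ultraproduct} $\cM_\cU$. It is a von Neumann algebra with faithful normal trace $\lim_\cU d_k^{-1}\Tr(X_k)$, see \cite[Appendix A]{BO}.

We consider von Neumann algebras $\cN$ with a faithful normal finite trace $\tau$, not necessarily normalized. We call $\cN$ \emph{matricial} if it embeds, not necessarily unitally, in some $\cM_\cU$ so that the traces agree up to a constant factor. This property passes to subalgebras, to corners $e\cN e$ and to matrix algebras over $\cN$.

Let $M_A,M_B,M_{AB}$ be the matrix algebras on $A$, $B$, $A\otimes B$. The trace $\Tr\otimes\tau$ of a matrix over $\cN$ is again denoted by $\tau$. In sums, products and inequalities we tensor with identities as needed. An \emph{extension over $\cN$} is a positive element $\sigma\in M_{AB}\otimes\cN$. Its marginals are
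\[
\sigma_{AE}=\Tr_B\sigma,\quad\sigma_{BE}=\Tr_A\sigma,\quad\sigma_E=\Tr_{AB}\sigma,\quad\sigma_{AB}=(\mathrm{id}\otimes\tau)(\sigma).
\]
We set $S(X)=\tau(\eta(X))$, define $I(\sigma)$ by \eqref{eq:I}, and write
\[
H(A|E)_\sigma=S(\sigma_{AE})-S(\sigma_E),\qquad H(A|BE)_\sigma=S(\sigma)-S(\sigma_{BE}).
\]
Thus $I(\sigma)=H(A|E)_\sigma-H(A|BE)_\sigma$. Approximating $\eta$ by polynomials shows that $S$ is continuous in the $L_2$-norm on sets that are bounded in operator norm.

\subsection{Entropy and affiliated operators}

We write $\supp X$ for the support projection of a positive operator $X$, and we let $\log X$ be zero on the kernel of $X$. The following standard facts apply to $\cN$ and to matrix algebras over it.

\begin{enumerate}[(F1)]
\item If $y$ is a rectangular matrix over $\cN$, then $S(yy^*)=S(y^*y)$, and the supports of $yy^*$ and $y^*y$ are equivalent projections. Equivalent projections have the same central support, and they have the same trace after multiplication by any central element of $\cN$.

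\item For positive $X\in M_B\otimes\cN$ we have $X\le|B|\Tr_BX$. This Pimsner--Popa inequality \cite{PP} follows by averaging over the $|B|^2$ Weyl unitaries on $B$.

\item The closed densely defined operators affiliated with $\cN$ form a $*$-algebra $\Aff(\cN)$, and $\Aff(M_A\otimes\cN)=M_A\otimes\Aff(\cN)$. For finitely many affiliated operators $T_i$ there are projections $p_n\uparrow1$ such that all $T_ip_n$ are bounded. If $T$ is self-adjoint and bounded below and $\sigma=yy^*$ is bounded, then
\[
\tau(\sigma T):=\tau(y^*Ty)=\sup_n\tau(\sigma\min(T,n))\in(-\infty,\infty]
\]
is additive in $\sigma$ and continuous along bounded increasing sequences. See \cite{FK}.

\item For bounded positive $X,Y$ with $\supp X\le\supp Y$, the relative entropy $D(X\|Y)=-S(X)+\tau(X(-\log Y))$ does not increase under partial traces or under trace preserving conditional expectations \cite[Chapter 5]{OP}. In particular, $-H(A|BE)_\sigma=D(\sigma\|1_A\otimes\sigma_{BE})$ does not increase when such an expectation is applied to $\cN$.
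\end{enumerate}

We will also need the behaviour of the entropy at the boundary of the positive cone.

\begin{lemma}\label{lem:log}
For positive $X,Y\in\cN$ and $\ep\downarrow0$ we have
\[
S(X+\ep Y)-S(X)=\big(\tau(Y(1-\supp X))+o(1)\big)\,\ep\log(1/\ep).
\]
\end{lemma}

\begin{proof}
Fix $\gamma>0$. Adding $\gamma\ep1$ to $X$ or to $X+\ep Y$ changes its entropy by at most $(\gamma\tau(1)+o(1))\,\ep\log(1/\ep)$. Moreover,
\[
S(X+\gamma\ep+\ep Y)-S(X+\gamma\ep)=-\int_0^\ep\tau\big(Y(1+\log(X+\gamma\ep+sY))\big)\,ds .
\]
By operator monotonicity, the logarithm lies between $\log(X+\gamma\ep)$ and $\log(X+(\gamma+\|Y\|)\ep)$. For fixed $a>0$, the functions $\log(t+a\ep)/\log\ep$ converge boundedly on $[0,\|X\|]$ to the indicator function of $\{0\}$. So the right hand side, divided by $\ep\log(1/\ep)$, tends to $\tau(Y(1-\supp X))$. Now let $\gamma\to0$.
\end{proof}

\subsection{Ultraproduct description of limits of flat extensions}

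\begin{proposition}\label{prop:ultra}
\begin{enumerate}[(i)]
\item Let $(\sigma^{(k)})$ be a sequence of $K$-flat extensions of $\rho$. Then there is an extension $\omega$ over a tracial ultraproduct with $\omega_{AB}=\rho$ and $I(\omega)=\lim_\cU I(\sigma^{(k)})$.
\item If $\sigma$ is an extension over a matricial algebra, then $H(A|E)_\sigma\ge-\tau(\sigma)\log|A|$, and $I(\sigma)\ge\tau(\sigma L)$ for every minorant $L$.
\end{enumerate}
\end{proposition}

\begin{proof}
The extensions $\omega$ over $\cM_\cU$ are exactly the classes of bounded sequences of positive semidefinite matrices $X_k$ on $A\otimes B\otimes\mathbb C^{d_k}$. Partial traces and continuous functional calculus commute with passing to the quotient. Together with homogeneity, this shows that $\omega_{AB}$, $H(A|E)_\omega$ and $I(\omega)$ are the limits along $\cU$ of the same quantities for the matrices $X_k/d_k$. This gives $(ii)$, because both inequalities hold for matrices and are unaffected by rescaling $\tau$.

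For $(i)$, let $d_k$ be the dimension of the extending system of $\sigma^{(k)}$ and set $X_k=d_k\sigma^{(k)}$. By (F2) and flatness, $\|X_k\|\le|A||B|K$.
\end{proof}

\section{The gap between $\Esq^K$ and $\Esq$}\label{sec:gap}

In this section we fix a minorant $L$ and a matricial algebra $\cN$. By Proposition~\ref{prop:ultra}, the function
\[
\Phi(\sigma)=I(\sigma)-\tau(\sigma L)
\]
is nonnegative on extensions over $\cN$. We also fix a nonzero extension $\omega$ with $\Phi(\omega)=0$. Our goal is to show that $I(\omega)=0$. After passing to a corner of $\cN$, we may assume that $\supp\omega_E=1$.

\subsection{A convex upper bound}

We replace the concave term $H(A|E)$ in $\Phi$ by its tangent at $\omega$. Define
\[
P=\supp\omega_{AE},\qquad W=P(\log\omega_E-\log\omega_{AE})P,\qquad Z=W-PLP .
\]
Here $W\in M_A\otimes\Aff(\cN)$ and $Z\in M_{AB}\otimes\Aff(\cN)$ are self-adjoint. For an extension $\sigma$ with $\sigma=P\sigma P$, set
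\[
\Psi(\sigma)=\tau(\sigma Z)-H(A|BE)_\sigma .
\]
The next lemma shows that this is well defined. We call $y\in M_{AB}\otimes\cN$ \emph{tame} if $y=Py$ and the operators $(\log\omega_E)y$ and $(\log\omega_{AE})y$ are bounded. In that case $Zy$ is bounded too. By (F3), for every affiliated operator $y=Py$ there are projections $p_n\uparrow1$ such that each $yp_n$ is tame.

\begin{lemma}\label{lem:tangent}
The operator $W$ is bounded below. If $\sigma=P\sigma P$ then $H(A|E)_\sigma\le\tau(\sigma W)$, with equality for $\sigma=\omega$. Consequently $\Psi(\sigma)\ge\Phi(\sigma)\ge0$ and $\Psi(\omega)=0$.
\end{lemma}

\begin{proof}
First let $\sigma=yy^*$ with $y$ tame. Both sides of the inequality $D(\sigma_E\|\omega_E)\le D(\sigma_{AE}\|\omega_{AE})$ are then finite, and rearranging it gives
\begin{equation}\label{eq:tame}
\tau(y^*Wy)\ge H(A|E)_\sigma\ge-\tau(y^*y)\log|A| .
\end{equation}
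Let $q\le P$ be the spectral projection of $W$ for $(-\infty,-\log|A|-1]$. Applied to tame elements $y=qp_n$, inequality \eqref{eq:tame} gives $qp_n=0$. So $q=0$, and $W$ is bounded below.

For general $\sigma=P\sigma P$, apply \eqref{eq:tame} to $y=\sigma^{1/2}p_n$ and let $n\to\infty$. Finally, $\omega^{1/2}$ is tame by (F2), because $t(\log t)^2$ is bounded near $0$. For $\sigma=\omega$ both relative entropies vanish, which gives equality.
\end{proof}

Let $\cN_0$ be the von Neumann subalgebra of $\cN$ generated by $1$ and by the entries of the matrices $P$ and $(W+i)^{-1}$. Then $W$ and $Z$ are affiliated with the corresponding matrix algebras over $\cN_0$.

\subsection{Supports of the minimizers}

\begin{lemma}\label{lem:support}
Let $\sigma=P\sigma P$ satisfy $\Psi(\sigma)=0$, and put $\Pi=\supp\sigma$ and $Q=\supp\sigma_{BE}$. Then $PQ=QP=\Pi$, and the operator $v_\sigma:=\Tr_BQ$ commutes with $\cN_0$.
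\end{lemma}

\begin{proof}
Note that $\Pi\le P$ and $\Pi\le Q$. For tame $w$, Lemma~\ref{lem:log} gives
\[
0\le\Psi(\sigma+\ep ww^*)=\big(\tau(w^*(\Pi-Q)w)+o(1)\big)\,\ep\log(1/\ep).
\]
Hence $(Q-\Pi)w=0$. Taking $w=Pp_n$ we obtain $(Q-\Pi)P=0$, so $QP=\Pi=PQ$.

Next we show that $Z$ commutes with $Q$. Let $y=\sigma^{1/2}$, and let $w$ be tame with $w=(P-\Pi)w$. Then $Qy=y$ and $Qw=0$, so $y^*w=0$. For real $t$ consider $\sigma_t=(y+tw)(y+tw)^*$. By (F1),
\[
S(\sigma_t)=S(y^*y+t^2w^*w).
\]
Let $\widehat y,\widehat w$ be the rectangular matrices obtained from $y,w$ by moving the row index belonging to $A$ to the columns. Then $(\sigma_t)_{BE}=(\widehat y+t\widehat w)(\widehat y+t\widehat w)^*$. As $Q$ does not act on $A$, we still have $Q\widehat y=\widehat y$ and $Q\widehat w=0$. Therefore
\[
S((\sigma_t)_{BE})=S(\widehat y^{\,*}\widehat y+t^2\widehat w^*\widehat w).
\]
Using Lemma~\ref{lem:log} again, we find
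\[
0\le\Psi(\sigma_t)=2t\,\mathrm{Re}\,\tau((Zw)^*y)+O(t^2\log(1/|t|)),
\]
and so $\mathrm{Re}\,\tau((Zw)^*y)=0$. Put $g=(P-\Pi)Zy$ and apply this to tame elements $w=gp_n$. Then $(Zw)^*y=p_ng^*g$ has trace $\tau(w^*w)$. Hence $g=0$, that is, $(P-\Pi)Z\Pi=0$. Since $Z=PZP$ is self-adjoint, it follows that
\[
ZQ=Z\Pi=\Pi Z=QZ .
\]

We now take the partial trace over $B$ of this identity. The relation $PQ=QP$ says that every entry of $P\in M_A\otimes\cN$ commutes with every entry of $Q\in M_B\otimes\cN$. Writing $L=\sum_sa_s\otimes b_s$, we get
\[
\Tr_B[PLP,Q]=\sum_sPa_sP\,\Tr_B[b_s,Q]=0 .
\]
As $W$ does not act on $B$, this gives $[W,v_\sigma]=\Tr_B[Z,Q]=0$. So $v_\sigma$ commutes with $(W+i)^{-1}$ as well as with $P$. Being self-adjoint, it commutes with $\cN_0$.
\end{proof}

Let $\cZ$ be the set of extensions $\sigma=P\sigma P$ over the smaller algebra $\cN_0$ that satisfy $\Psi(\sigma)=0$. From now on, ``central'' refers to $\cN_0$.

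\begin{lemma}\label{lem:Z}
The set $\cZ$ contains an extension $\sigma$ with $I(\sigma)=I(\omega)$. Moreover, for every $\sigma\in\cZ$:
\begin{enumerate}[(i)]
\item $I(\sigma)=\tau(\sigma L)\ge0$;
\item $c\sigma\in\cZ$ for every central projection $c$;
\item $v_\sigma$ is central, and $v_\sigma\ge|B|^{-1}\supp v_\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Claim $(i)$ follows from $0\le\Phi\le\Psi$, and $(ii)$ from $\Psi(c\sigma)+\Psi((1-c)\sigma)=\Psi(\sigma)$.

For $(iii)$, note that $v_\sigma$ lies in $\cN_0$, so it is central by Lemma~\ref{lem:support}. Let $c$ be its spectral projection for $[0,s]$, where $s<|B|^{-1}$. By (F2) the projection $cQ$ has norm less than $1$. Hence $cQ=0$ and $cv_\sigma=0$.

Finally, let $\sigma$ be the image of $\omega$ under the trace preserving conditional expectation onto $M_{AB}\otimes\cN_0$. Then $\sigma=P\sigma P$, $\tau(\sigma Z)=\tau(\omega Z)$ and $\tau(\sigma L)=\tau(\omega L)$. By (F4) we have $\Psi(\sigma)\le\Psi(\omega)=0$. So $\sigma\in\cZ$, and $I(\sigma)=I(\omega)$ by $(i)$.
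\end{proof}

\subsection{The complementary extension}

We now describe the purifying system. Let $\sigma\in\cZ$ be nonzero, with support $\Pi$. Let $y_r$ be the rows of the matrix $y=\sigma^{1/2}$, where $r=(a,b)$ runs over a product basis of $A\otimes B$. Define
\[
\widetilde\cN=\Pi(M_{AB}\otimes\cN_0)\Pi,\qquad\ts=(y_r^*y_s)_{r,s}\in M_{AB}\otimes\widetilde\cN .
\]
This is an extension over a matricial algebra, and we write $F$ instead of $E$ in its marginals. We have $\ts_F=\sigma$ and $\ts_{AB}=\sigma_{AB}^{\sf T}$. Since $\sigma=(y_ry_s^*)_{r,s}$, each of the pairs
\begin{equation}\label{eq:pairs}
(\ts,\sigma_E),\qquad(\ts_{AF},\sigma_{BE}),\qquad(\ts_{BF},\sigma_{AE}),\qquad(\ts_F,\sigma)
\end{equation}
has the form $(G^*G,GG^*)$, for a block matrix $G$ with blocks $y_r$. In particular $I(\ts)=I(\sigma)$.

For a projection $z\in\widetilde\cN$ put $\sigma_z=yzy$. Replacing $y_r$ by $y_rz$ shows that $z\ts z$ and $\sigma_z$ are related in the same way. Hence
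\begin{equation}\label{eq:dual}
H(A|F)_{z\ts z}=-H(A|BE)_{\sigma_z}.
\end{equation}

\begin{lemma}\label{lem:split}
Let $\widetilde Q=\supp\ts_{BF}$ and $\widetilde v=\Tr_B\widetilde Q\in\widetilde\cN$. For every spectral projection $z$ of $\widetilde v$, both $\sigma_z$ and $\sigma_{\Pi-z}$ belong to $\cZ$.
\end{lemma}

\begin{proof}
We have $I(\ts)=\tau(\ts L^{\sf T})$, and $\supp\ts_F$ is the unit of $\widetilde\cN$. So Lemmas~\ref{lem:tangent} and~\ref{lem:support} apply with $(L,\cN,\omega)$ replaced by $(L^{\sf T},\widetilde\cN,\ts)$. We mark the resulting objects by a tilde. By Lemma~\ref{lem:support}, $z$ commutes with $\widetilde P$ and $\widetilde W$, and thus with $\widetilde Z$.

Consider $\theta=z\ts z+(\Pi-z)\ts(\Pi-z)$. It is supported on $\widetilde P$, and it is the image of $\ts$ under a trace preserving conditional expectation. By (F4),
\[
0\le\widetilde\Phi(\theta)\le\widetilde\Psi(\theta)\le\widetilde\Psi(\ts)=0 .
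\]
The equality $\widetilde\Phi(\theta)=\widetilde\Psi(\theta)$ gives
\[
H(A|F)_\theta=\tau(\theta\widetilde W)=\tau(\ts\widetilde W)=H(A|F)_{\ts}.
\]
By \eqref{eq:dual}, this means that $H(A|BE)_{\sigma_z}+H(A|BE)_{\sigma_{\Pi-z}}=H(A|BE)_\sigma$. As $\sigma_z+\sigma_{\Pi-z}=\sigma$, we obtain $\Psi(\sigma_z)+\Psi(\sigma_{\Pi-z})=0$. Both terms are nonnegative, so both vanish.
\end{proof}

\subsection{Counting dimensions}

We can now identify the cases of equality in Proposition~\ref{prop:ultra}.

\begin{theorem}\label{thm:zero}
Let $L$ be a minorant and let $\omega$ be an extension over a matricial algebra. If $I(\omega)=\tau(\omega L)$, then $I(\omega)=0$.
\end{theorem}

\begin{proof}
We keep the notation above and assume that $I(\omega)>0$. By Lemma~\ref{lem:Z} we can define
\[
m=\inf\{\|v_\sigma\|:\ \sigma\in\cZ,\ I(\sigma)>0\}.
\]
Choose $\sigma\in\cZ$ with $I(\sigma)>0$ and $\|v_\sigma\|<m+|B|^{-1}$. By Lemma~\ref{lem:Z}, $c\mapsto\tau(c\sigma L)$ is a positive normal functional on the center. After multiplying $\sigma$ by the support of this functional, we may assume for all central projections $c$ that
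\begin{equation}\label{eq:faithful}
I(c\sigma)=0\ \Longrightarrow\ c\sigma=0 .
\end{equation}
Write $v=v_\sigma$ and $e=\supp v$, and let $\Pi,Q,\widetilde Q,\widetilde v$ be the operators associated with $\sigma$. Since $\supp\omega_E=1$, the functional $c\mapsto\tau(cP)$ is faithful on the center. Here the trace is that of $M_A\otimes\cN_0$.

\smallskip
\emph{Step 1: $\widetilde v=u\Pi$ for a central element $u=ue$.}
Let $z$ be a spectral projection of $\widetilde v$. By Lemma~\ref{lem:split}, $\sigma_1=\sigma_z$ and $\sigma_2=\sigma_{\Pi-z}$ lie in $\cZ$. Their supports $\Pi_1,\Pi_2$ are equivalent to $z$ and $\Pi-z$, by (F1). Put $v_i=v_{\sigma_i}$ and $c_i=\supp v_i$. Lemma~\ref{lem:support} gives $\Tr_B\Pi_i=v_iP$ and $\Tr_B\Pi=vP$. So for every central $c$,
\[
\tau(c(v_1+v_2)P)=\tau(c\Pi_1)+\tau(c\Pi_2)=\tau(c\Pi)=\tau(cvP).
\]
Therefore $v_1+v_2=v$.

Suppose that $c=c_1c_2$ is nonzero. Lemma~\ref{lem:Z}$(iii)$ gives $\|cv_i\|\le\|v\|-|B|^{-1}<m$ for $i=1,2$. By the definition of $m$, we then have $I(c\sigma_1)=I(c\sigma_2)=0$. By Lemma~\ref{lem:Z}$(i)$ also $I(c\sigma)=0$, so $c\sigma=0$ by \eqref{eq:faithful}. Thus $cv=0$, which contradicts $cv\ge|B|^{-1}c$.

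So $c_1c_2=0$. Since $\Pi_i\le c_i$, we have $z\le c_1$ and $\Pi-z\le c_2$, and hence $z=c_1\Pi$. This holds for every spectral projection of $\widetilde v$, which proves the claim.

\smallskip
\emph{Step 2: $uv=e$.}
By \eqref{eq:pairs}, the projection $\widetilde Q$ is equivalent to
\[
\supp\sigma_{AE}=\supp(\Tr_B\Pi)=eP .
\]
Hence, for every central $c$,
\[
\tau(cuvP)=\tau(cu\Pi)=\tau(c\widetilde v)=\tau(c\widetilde Q)=\tau(ceP),
\]
and the claim follows.

\smallskip
\emph{Step 3: $I(\sigma)\le0$.}
By (F4) we have $D(\sigma_E\|v)\le D(\sigma_{BE}\|Q)=-S(\sigma_{BE})$, that is,
\[
S(\sigma_{BE})-S(\sigma_E)\le\tau(\sigma\log v).
\]
The same inequality for $\ts$, combined with \eqref{eq:pairs} and Step 1, reads
\[
S(\sigma_{AE})-S(\sigma)=S(\ts_{BF})-S(\ts_F)\le\tau(\ts_F\log\widetilde v)=\tau(\sigma\log u).
\]
The left hand sides add up to $I(\sigma)$, and the right hand sides add up to zero by Step 2. This contradicts the choice of $\sigma$.
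\end{proof}

\begin{theorem}\label{thm:gap}
If $\rho$ is an entangled state of full rank, then $\Esq^K(\rho)>\Esq(\rho)$ for every $K\ge1$.
\end{theorem}

\begin{proof}
Otherwise there are $K$-flat extensions $\sigma^{(k)}$ of $\rho$ with $I(\sigma^{(k)})\to2\Esq(\rho)$. Let $\omega$ be given by Proposition~\ref{prop:ultra}, and let $L$ be given by Lemma~\ref{lem:minorant}. Then $I(\omega)=2\Esq(\rho)=\tau(\omega L)$. Theorem~\ref{thm:zero} gives $\Esq(\rho)=0$, whereas $\Esq$ is positive on entangled states \cite{BCY,LW}.
\end{proof}

Every extension is $|E|$-flat. On the other hand, a separable state is a finite mixture of product states, and storing the index in $E$ gives an extension with $I(\sigma)=0$. We therefore have the following characterization.

\begin{corollary}\label{cor:attain}
For a state $\rho$ of full rank, the infimum in \eqref{eq:Esq} is attained if and only if $\rho$ is separable.
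\end{corollary}

\section{Strict lower bounds to the entanglement cost}\label{sec:cost}

In this section all systems are finite dimensional, and Corollary~\ref{cor:attain} is the only earlier result that we need. We use two published theorems.

\begin{itemize}
\item (Fawzi and Renner \cite{FR}.) For every state $\sigma$ on $B\otimes B'\otimes A'$ there is a channel $\cR$ from $B'$ to $B\otimes B'$ with $\|\sigma-\cR(\sigma_{B'A'})\|_1\le2\sqrt{I(B:A'|B')_\sigma}$.
\item (Alicki and Fannes \cite{AF}.) The conditional entropy of $B$ given another system is uniformly continuous in trace norm, with a modulus that depends only on $|B|$.
\end{itemize}

\subsection{Measuring an approximate Markov chain}

We first show that if conditioning on a quantum system almost decouples $B$ from $A'$, then conditioning on a suitable measurement of that system does so too. The dimensions of $A'$ and $B'$ are not bounded.

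\begin{lemma}\label{lem:measure}
Fix $B$, and let $\sigma^{(k)}$ be states on $B\otimes B'_k\otimes A'_k$ with $I(B:A'_k|B'_k)\to0$. For every $\ep>0$ there are infinitely many $k$ for which some measurement on $B'_k$, with outcome $C$ in a finite set, satisfies $I(B:A'_k|C)\le\ep$.
\end{lemma}

\begin{proof}
We drop the index $k$ from the notation. Fix a finite informationally complete measurement $(N_x)$ on $B$, and Hermitian matrices $D_x$ such that $Y=\sum_x\Tr(N_xY)D_x$ for all $Y\in M_B$.

Starting from $\sigma$, apply the channel $\cR$ to $B'$ repeatedly. This produces systems $B_1,B_2,\dots$ in addition to $B_0=B$. Measuring them gives random variables $X_0,X_1,\dots$. For an $M_B$-valued function $g$ of $X_0,\dots,X_n$ put
\[
\langle g\rangle=\sum_{\mathbf x}g(\mathbf x)\otimes\xi_{\mathbf x},
\]
where $\xi_{\mathbf x}$ is the subnormalized state of $A'$ for the outcomes $\mathbf x$. Note that $\|\langle g\rangle\|_1\le\mathbb E\|g\|_1$.

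The joint state of $A'$ and $(X_1,\dots,X_{n+1})$ arises from $\cR(\sigma_{B'A'})$ by the same channel that produces the joint state of $A'$ and $(X_0,\dots,X_n)$ from $\sigma$. Hence shifting the arguments of a fixed function $g$ by a fixed amount changes $\langle g\rangle$ by $o(1)$ in trace norm, as $k\to\infty$. In particular, after passing to a subsequence, the finite dimensional distributions of $(X_i)$ converge to those of a stationary process.

Let $\gamma>0$. On the convex hull of the matrices $D_x$, choose a finite continuous partition of unity $(f_c)$ and points $s_c$ such that $\|s-s_c\|_1\le\gamma$ whenever $f_c(s)>0$. Put
\[
Y_{i,m}=\frac1m\sum_{j=1}^mD_{X_{i+j}} .
\]
Our measurement generates $X_1,\dots,X_m$ and outputs $c$ with probability $f_c(Y_{0,m})$. It acts on $B'$ only. The subnormalized state of $BA'$ for the outcome $c$ is $\sigma^c=\langle f_c(Y_{0,m})D_{X_0}\rangle$. We will bound
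\[
\Delta:=\sum_c\|\sigma^c-s_c\otimes\sigma^c_{A'}\|_1=\sum_c\big\|\langle f_c(Y_{0,m})(D_{X_0}-s_c)\rangle\big\|_1 .
\]

By the mean ergodic theorem there is an $\ell$ such that the limit process satisfies $\mathbb E\|Y_{0,\ell}-Y_{0,m}\|_1\le\gamma$ for all $m\ge\ell$. For $1\le i\le\ell$ we have $\|Y_{i,m}-Y_{0,m}\|_1=O(\ell/m)$. So we can fix $m\ge\ell$, independently of $k$, such that for these $i$ and all outcomes,
\[
\sum_c|f_c(Y_{i,m})-f_c(Y_{0,m})|\,\|D_{X_i}-s_c\|_1\le\gamma .
\]
Inside the brackets defining $\Delta$, shift the arguments by $i$, replace $Y_{i,m}$ by $Y_{0,m}$, and average over $1\le i\le\ell$. This gives
\begin{align*}
\Delta&\le\sum_c\big\|\langle f_c(Y_{0,m})(Y_{0,\ell}-s_c)\rangle\big\|_1+\gamma+o(1)\\
&\le\mathbb E\|Y_{0,\ell}-Y_{0,m}\|_1+2\gamma+o(1).
\end{align*}
Thus $\Delta\le4\gamma$ for all large $k$ in the subsequence.

Let $p_c=\Tr\sigma^c$, and omit the outcomes with $p_c=0$. Tracing out $A'$ shows that $\sum_c\|\sigma^c_B-p_cs_c\|_1\le4\gamma$. So the state $\bigoplus_c\sigma^c$ of $CBA'$ is within $8\gamma$ of the state $\bigoplus_cp_c^{-1}\sigma^c_B\otimes\sigma^c_{A'}$. For the latter, $I(B:A'|C)=H(B|C)-H(B|A'C)$ vanishes. The lemma now follows from the Alicki--Fannes theorem, once $\gamma$ is small enough in terms of $\ep$ and $|B|$.
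\end{proof}

\subsection{Irreversibility of full rank states}

\begin{proposition}\label{prop:classical}
If a state $\rho$ satisfies $E_I(\rho)=\Esq(\rho)$, then the infimum in \eqref{eq:Esq} is attained by a finite classical register.
\end{proposition}

\begin{proof}
For any extension of $\rho$ by $A',B'$, the chain rule gives
\begin{equation}\label{eq:chain}
I(AA':BB')-I(A':B')=I(B:A'|B')+I(A:BB'|A'),
\end{equation}
and $I(A:BB'|A')\ge I(A:B|A'B')\ge2\Esq(\rho)$. Hence, along a minimizing sequence for $E_I(\rho)$, the first term on the right of \eqref{eq:chain} tends to $0$ and the second tends to $2\Esq(\rho)$.

Given $\ep>0$, measure $B'$ as in Lemma~\ref{lem:measure}. Data processing and the chain rule give
\begin{align*}
I(A:BB'|A')&\ge I(A:BC|A')\ge I(A:B|A'C)\\
&=I(AA':B|C)-I(A':B|C)\\
&\ge I(A:B|C)-\ep\ge2\Ecl(\rho)-\ep .
\end{align*}
It follows that $\Ecl(\rho)=\Esq(\rho)$.

Finally, $2\Ecl(\rho)$ is the least $t$ for which $(\rho,t)$ lies in the convex hull of the graph of $I(A:B)$ over the set of states. This graph is a compact subset of a finite dimensional space, so its convex hull is compact by Carath\'eodory's theorem. Hence $\Ecl(\rho)$ is attained by a finite mixture.
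\end{proof}

\begin{theorem}\label{thm:irr}
Every entangled state $\rho$ of full rank satisfies
\[
E_D(\rho)\le\Esq(\rho)<E_I(\rho)\le E_C(\rho).
\]
\end{theorem}

\begin{proof}
The first inequality is from \cite{CW}. We have $\Esq(\rho)\le E_I(\rho)$ by \eqref{eq:chain}, and equality is excluded by Proposition~\ref{prop:classical} and Corollary~\ref{cor:attain}.

The last inequality is from \cite{YHW}, and we recall the argument. Let $E_F(\rho^{\otimes n})$ be the least average entanglement entropy in a decomposition of $\rho^{\otimes n}$ into pure states. Let $J,J'$ be two copies of the classical index of an optimal decomposition, and put
\[
\alpha_k=I(A_1\dots A_kJ:B_1\dots B_kJ').
\]
Then $\alpha_k-\alpha_{k-1}\ge2E_I(\rho)$ for each $k$, and $\alpha_n-\alpha_0=2E_F(\rho^{\otimes n})$. So $E_I(\rho)\le E_F(\rho^{\otimes n})/n$, and the right hand side tends to $E_C(\rho)$ by \cite{HHT}.
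\end{proof}

Since $\Esq$ also bounds the distillable secret key from above (see \cite{CSW}), the key rate of an entangled state of full rank is strictly smaller than its entanglement cost as well.

We end with the limits of these results. The rank assumption cannot be dropped: a pure entangled state is reversible, and all its extensions are optimal. We used the assumption only in Lemma~\ref{lem:minorant}, so both theorems hold at every entangled state where $\Esq$ has a subgradient. The proofs give no numerical value for the gaps. They also leave open whether the infimum can be attained on an infinite dimensional Hilbert space, and whether $\Esq$ can be computed to a prescribed precision.

\end{document}
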